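# Highest weight modules of simple affine vertex algebras: twisted sectors and Kazhdan–Lusztig cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the twisted highest weight modules of the simple affine vertex algebra $L_k(\mathfrak g)$ for every diagram automorphism and every admissible level, and we prove that its twisted category $\mathcal O$ is semisimple. This proves a conjecture of Kanade. At every rational level above the critical one, admissible or not, we prove that the untwisted simple modules with $\mathfrak g$-integral highest weight are described by a single two-sided Kazhdan–Lusztig cell. This classifies the simple ordinary modules and proves the left cell parametrization conjectured by Shan, Yan and Zhao. Both results use a translation principle for annihilators that changes the level.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$ and highest root $\theta$, normalized by $(\theta|\theta)=2$. Let $V^k$ be the universal affine vertex algebra, $N_k$ its maximal ideal, and $L_k=V^k/N_k$. All modules are weak modules. We ask which highest weight modules, twisted or untwisted, are $L_k$-modules. At a noncritical level $N_k=0$ unless
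$$\kappa:=k+h^\vee=p/q,\qquad p,q\in\mathbb Z_{>0},\quad \gcd(p,q)=1,$$
so we assume this throughout.

### Previous results

For $k\in\mathbb Z_{\ge0}$ the answer is the integrable modules, by Frenkel–Zhu [FZ] and, in the twisted case, Li [Li]. At admissible levels, Arakawa [A2] classified the untwisted highest weight modules and proved the Adamović–Milas conjecture [AM] that category $\mathcal O$ is semisimple. Arakawa and van Ekeren [AvE] then determined the Zhu algebra. Inner twists reduce to the untwisted case.

For outer twists at non-integer admissible levels, the only case I know to have been treated is $\mathfrak{sl}_{2\ell+1}$ at $k=-\ell-\frac12$. Kanade [Kan] settled it by computing with a singular vector. He conjectured that the twisted category $\mathcal O$ is semisimple, with finitely many simple objects, in all types and at all admissible levels.

At non-admissible levels, classifications were known in special families. Shan, Yan and Zhao pose the general problem in [SYZ]. For simply laced $\mathfrak g$ and integer levels attached to distinguished nilpotent orbits, they conjecture that the simple modules in the vacuum block are indexed by a left cell [SYZ, Conjecture 5.2.1]. Jin [Jin] proved this in type $D$ at level $-1$. Recently, generators of $N_k$ were described in [JSW], and the quasi-lisse levels were classified in [ADS].

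### New results

Call an affine weight $\lambda$ *dominant* if $\langle\lambda+\rho,\beta^\vee\rangle\notin\mathbb Z_{<0}$ for all positive real roots $\beta$. Call it *regular dominant* if these numbers are also nonzero.

Let $\sigma\neq1$ be a diagram automorphism of $\mathfrak g$, so that $\mathfrak g$ is simply laced. Put $\mathfrak t=\mathfrak h^\sigma$, $\ell=\dim\mathfrak t$ and $\bar\lambda=\lambda|_{\mathfrak t}$. Let $\bar\rho$ be the Weyl vector of $\mathfrak g^\sigma$, and let $X\subset\mathfrak t^*$ be the restriction of the weight lattice of $\mathfrak g$.

**Theorem A.** *Let $k$ be admissible, that is, $p\ge h^\vee$.*

1. *A simple highest weight module $L(\lambda)$ of level $k$ over the twisted affine Lie algebra is a $\sigma$-twisted $L_k$-module if and only if $\lambda$ is regular dominant and*
$$\bar\lambda+\bar\rho\in p\bar\rho+\tfrac1qX.$$
2. *There are $q^\ell n_\sigma$ such modules, where $n_\sigma$ is the number of $\sigma$-invariant dominant integral weights $\mu$ of $\mathfrak g$ with $(\mu|\theta)\le p-h^\vee$.*
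3. *Every $\sigma$-twisted $L_k$-module in which each vector is killed by a power of $\hat{\mathfrak n}_+$ is a direct sum of these modules. In particular, Kanade's conjecture holds.*
4. *The twisted Zhu algebra $A_\sigma(L_k)$ is a finite product of simple algebras $U(\mathfrak g^\sigma)/J$. Here $J$ runs over the distinct annihilators of the top spaces of these modules.*

Every outer automorphism of finite order is conjugate to some $\sigma e^{2\pi i\,\mathrm{ad}\,y}$ with $y\in\mathfrak t$ [K, Ch. 8]. Li's $\Delta$-operator [Li] identifies its twisted modules with $\sigma$-twisted modules. So the classification covers every realization of the twisted affine algebra.

Now let $\mathfrak g$ be arbitrary and $\sigma=1$. Let $P_k$ be the set of weights $\lambda$ of level $k$ for which $\bar\lambda$ is an integral weight of $\mathfrak g$. These weights share one integral Weyl group $\mathsf W$, which is an affine Weyl group. Write $\lambda=w(\lambda)\cdot\xi$, where $\xi$ is dominant with stabilizer $\mathsf W_\xi$, and $w(\lambda)$ is longest in its coset $w(\lambda)\mathsf W_\xi$. Let $w_\xi$ be the longest element of $\mathsf W_\xi$.

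**Theorem B.** *Let $k+h^\vee$ be any positive rational number.*

1. *For $\lambda\in P_k$, the module $L(\lambda)$ is an $L_k$-module if and only if $w(\lambda)$ and $w(k\Lambda_0)$ lie in the same two-sided cell of $\mathsf W$.*
2. *Let $\xi\in P_k$ be dominant, and suppose its block contains a nonzero $L_k$-module, as the vacuum block does. Then the simple $L_k$-modules in that block are exactly the $L(w\cdot\xi)$ with $w$ in the left cell of $w_\xi$.*

Part 1 classifies the simple ordinary $L_k$-modules, since these have $\bar\lambda$ dominant integral. Part 2 proves the parametrization conjectured in [SYZ], with no restriction on the type, the denominator or the orbit. At non-admissible levels we do not classify twisted modules, or modules with non-integral $\bar\lambda$.

Theorem B is modelled on the Joseph–Vogan description of the primitive spectrum of $U(\mathfrak g)$. Annihilators in $V^k$ were studied by Frenkel and Malikov [FM]. I recall that Dhillon and Færgeman have announced related results on cells; I have not seen a proof and do not use them.

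## 2. Preliminaries

In §§2–3, $\sigma$ is a diagram automorphism of order $r$, possibly the identity. For $n\in\frac1r\mathbb Z$ put $\mathfrak g_n=\{a:\sigma a=e^{2\pi in}a\}$, and set
$$\hat{\mathfrak g}_\sigma=\bigoplus_n\mathfrak g_nt^n\oplus\mathbb CK,\qquad \hat{\mathfrak n}_\pm=\mathfrak n_\pm^\sigma\oplus\bigoplus_{\pm n>0}\mathfrak g_nt^n .$$
After adjoining the degree derivation this is an affine Kac–Moody algebra, with Chevalley generators $e_i,f_i$ and $\rho(K)=h^\vee$.

The $\sigma$-twisted $V^k$-modules are the smooth $\hat{\mathfrak g}_\sigma$-modules of level $k$. If $\Lambda$ is dominant integral of level $n$, then $L(\Lambda)$ is a twisted $L_n$-module [Li]. Adding a multiple of $\delta$ to a highest weight does not change the vertex algebra module, and we do so freely.

Let $\Delta(\lambda)$ and $W(\lambda)$ be the integral root system and integral Weyl group of $\lambda$. We use three standard facts.

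* **Linkage** [KK]. The highest weights of the composition factors of the Verma module $M(\lambda)$ are obtained from $\lambda$ by steps $\mu\mapsto s_\beta\cdot\mu$, with $\beta>0$ real and $\langle\mu+\rho,\beta^\vee\rangle\in\mathbb Z_{>0}$.
* **Blocks** [DGK, KT]. Category $\mathcal O$ splits into blocks $\mathcal O_\xi$ indexed by dominant $\xi$, with simple objects $L(w\cdot\xi)$, $w\in W(\xi)$. The stabilizer $W_\xi$ is a finite parabolic subgroup, and $\xi-w\cdot\xi$ is a sum of positive integral roots.
* **The Kac–Wakimoto formula** [KW]. If $\lambda$ is regular dominant, then $\operatorname{ch}L(\lambda)=\sum_{w\in W(\lambda)}\operatorname{sgn}(w)\operatorname{ch}M(w\cdot\lambda)$.

Define $c_M$ by $\operatorname{ch}M=\sum_\mu c_M(\mu)\operatorname{ch}M(\mu)$. Let $\xi,\xi'$ be dominant with integral difference, and let $\Lambda$ be dominant integral. For $M\in\mathcal O_\xi$, let $TM$ be the component of $M\otimes L(\Lambda)$ in $\mathcal O_{\xi'}$. Weyl invariance of $\operatorname{ch}L(\Lambda)$ gives
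$$c_{TM}(y\cdot\xi')=\sum_{u\in W(\xi)/W_\xi}\dim L(\Lambda)_{\xi'-u\cdot\xi}\;c_M(yu\cdot\xi).\tag{1}$$
The sum is finite, because a nonzero term has $u\cdot\xi\ge\xi'-\Lambda$.

Suppose in addition that $\xi'$ is regular and $\xi'-\xi$ is Weyl conjugate to $\Lambda$. If $u\cdot\xi\ne\xi$, then
$$|\xi'-u\cdot\xi|^2-|\Lambda|^2=2(\xi'+\rho\,|\,\xi-u\cdot\xi)>0,$$
so $\xi'-u\cdot\xi$ is not a weight of $L(\Lambda)$ [K, Prop. 11.4]. In this case (1) becomes
$$c_{TM}(y\cdot\xi')=c_M(y\cdot\xi).\tag{2}$$

## 3. Annihilators

For a twisted $V^k$-module $M$, the set $\operatorname{Ann}M=\{b\in V^k:Y_M(b,z)=0\}$ is an ideal. A nonzero $M$ is an $L_k$-module exactly when $\operatorname{Ann}M=N_k$. For any ideal $I$ we have $\operatorname{Ann}(V^k/I)=I$.

### Changing the level

**Lemma 1.** *Let $M$ be a twisted module over a vertex algebra $B$, and let $b\in B$. Then $\{v:Y(b,z)v=0\}$ is a submodule.*

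*Proof.* If $Y(b,z)v=0$ and $a\in B$, locality gives $(z-w)^NY(b,z)Y(a,w)v=0$ for large $N$. Multiplication by $z-w$ is injective on $M((z^{1/r}))((w^{1/r}))$. ∎

For an ideal $I\subset V^k$ and $n\in\mathbb Z_{\ge0}$, let $I^{[n]}$ be the kernel of the diagonal homomorphism
$$V^{k+n}\longrightarrow (V^k/I)\otimes L_n.$$

**Lemma 2.** *Let $L$ be a simple highest weight module with annihilator $I$, and let $\Lambda$ be dominant integral of level $n$. Every nonzero submodule of $L\otimes L(\Lambda)$ for the diagonal action has annihilator $I^{[n]}$.*

*Proof.* By the density theorem, for any $M$ the $V^k\otimes L_n$-submodules of $M\otimes L(\Lambda)$ have the form $M'\otimes L(\Lambda)$. Likewise, the ideals of $V^k\otimes L_n$ have the form $I'\otimes L_n$. So $L\otimes L(\Lambda)$ is simple over $V^k\otimes L_n$, with annihilator $I\otimes L_n$. By Lemma 1, a field that kills one nonzero vector of this module is zero. ∎

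**Proposition 3 (translation principle).** *Let $k$ be admissible, $\lambda$ regular dominant of level $k$, and $\Lambda$ dominant integral of level $n$. Then $L(\lambda)$ is a twisted $L_k$-module if and only if $L(\lambda+\Lambda)$ is a twisted $L_{k+n}$-module.*

*Proof.* Take $\xi=\lambda$ and $\xi'=\lambda+\Lambda$. By (2), $TM(\lambda)$ has the character of $M(\lambda+\Lambda)$. Its highest vector generates a free $U(\hat{\mathfrak n}_-)$-module, so $TM(\lambda)=M(\lambda+\Lambda)$.

Hence, for a nonzero quotient $M$ of $M(\lambda)$, the module $TM$ is generated by the highest vector of $M\otimes L(\Lambda)$. By (2) and the Kac–Wakimoto formula, $TM$ is simple if and only if $M$ is.

Let $I=\operatorname{Ann}L(\lambda)$. Taking $M=L(\lambda)$, Lemma 2 gives $\operatorname{Ann}L(\lambda+\Lambda)=I^{[n]}$. Now apply the previous paragraph to the untwisted algebra, with weights $k\Lambda_0$ and $n\Lambda_0$, and with $M=V^k/I$. It shows that $V^{k+n}/I^{[n]}$ is simple if and only if $V^k/I$ is. ∎

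### Reflections

The next lemma uses Arkhipov's twisting functor. It extends the affine Duflo–Joseph lemma of [A2]; compare also [GS].

**Lemma 4.** *Suppose $f_i$ acts injectively on $M\in\mathcal O_\xi$. There is a module $\mathsf S_iM\in\mathcal O$, killed by $\operatorname{Ann}M$, with $c_{\mathsf S_iM}(\mu)=c_M(s_i\cdot\mu)$.*

*Proof.* Let $\mathsf S_iM$ be $M[f_i^{-1}]/M$, twisted by the automorphism $e^{\operatorname{ad}f_i}e^{-\operatorname{ad}e_i}e^{\operatorname{ad}f_i}$. The module $M$ is free over $\mathbb C[f_i]$, and
$$\chi:=\operatorname{ch}(M/f_iM)=\sum_\mu c_M(\mu)e^\mu\prod_{\beta>0,\ \beta\ne\alpha_i}(1-e^{-\beta})^{-\operatorname{mult}\beta}.$$
Since $|\mu+\rho|^2$ is constant on the support of $c_M$, the series $\chi$ has finite support on each line parallel to $\alpha_i$. Thus
$$\operatorname{ch}\mathsf S_iM=s_i(\chi)\,\frac{e^{-\alpha_i}}{1-e^{-\alpha_i}}.$$
The product in $\chi$ is $s_i$-invariant, so this is the asserted character.

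Let $\mathcal I$ be the span of the modes of $\operatorname{Ann}M$ in the completed enveloping algebra. For $a\in\mathfrak g_m$ we have
$$[at^m,Y(b,z)]=\sum_{j\ge0}\binom mj z^{m-j}\,Y(a_{(j)}b,z).\tag{3}$$
So $\mathcal I$ is stable under $\operatorname{ad}e_i$ and $\operatorname{ad}f_i$. Both act locally nilpotently on $\mathcal I$, because the relevant $a_{(j)}$ shift the $\mathfrak t$-weight without raising the conformal weight. Commuting $\mathcal I$ past powers of $f_i^{-1}$ shows that it kills the smooth module $M[f_i^{-1}]$. The twisting automorphism preserves $\mathcal I$. ∎

**Corollary 5.**

1. *If $\alpha_i\notin\Delta(\lambda)$, then $\mathsf S_iL(\lambda)=L(s_i\cdot\lambda)$, and this module has the same annihilator as $L(\lambda)$.*
2. *Let $\beta$ be a simple root of $\Delta(\lambda)$. The character with coefficients $\mu\mapsto c_{L(\lambda)}(s_\beta\cdot\mu)$ is either $-\operatorname{ch}L(\lambda)$ or the character of a module killed by $\operatorname{Ann}L(\lambda)$.*

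*Proof.* (1) By $\mathfrak{sl}_2$-theory, $f_i$ is injective on every module in the blocks of $\lambda$ and $s_i\cdot\lambda$. Since $s_i$ keeps the positive integral roots positive, $\mathsf S_iL(\lambda)$ has highest weight $s_i\cdot\lambda$. On characters, $\mathsf S_i$ is an involution that takes characters of modules to characters of modules. It therefore takes simple characters to simple characters. Lemma 4 gives both inclusions of annihilators.

(2) If $\beta$ is not a simple root of $\hat{\mathfrak g}_\sigma$, choose $j$ with $\langle\beta,\alpha_j^\vee\rangle>0$. Then $\alpha_j\notin\Delta(\lambda)$, and $s_j\beta$ is a simple root of $\Delta(s_j\cdot\lambda)$ of smaller height. Conjugating by $\mathsf S_j$ and using induction, we may assume $\beta=\alpha_i$. On the simple module $L(\lambda)$, the operator $f_i$ is locally nilpotent or injective. The first case gives the first alternative, and Lemma 4 gives the second. ∎

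### Top spaces

**Lemma 6.** *Let $L$ be a simple highest weight module with lowest energy space $L_{\rm top}$. Let $E\subset V^k$ be a $\mathfrak g$-submodule of a single conformal weight. Suppose that $a_{(j)}E\subset\operatorname{Ann}L$ for all $a\in\mathfrak g$ and $j>0$, and that $E\not\subset\operatorname{Ann}L$. Then there is a nonzero $\mathfrak g^\sigma$-homomorphism $E\to\operatorname{End}L_{\rm top}$.*

*Proof.* Let $\mathcal E\ne0$ be the span of the modes of $E$ on $L$. By (3), it is stable under commutators with $\hat{\mathfrak g}_\sigma$. Put $\mathfrak L_-=\bigoplus_{n<0}\mathfrak g_nt^n$. Then $L=\mathcal EL=U(\mathfrak L_-)\,\mathcal EL_{\rm top}$. So some mode of degree zero is nonzero on $L_{\rm top}$, and taking degree zero modes gives the homomorphism. ∎

## 4. Theorem A: necessity

In §§4–6, $k$ is admissible. Put $x=\bar\lambda+\bar\rho$, and write $M[x]$ and $L[x]$ for $M(\lambda)$ and $L(\lambda)$. Set $\mathcal X=p\bar\rho+\frac1qX$. Let $\Phi$ be the root system of $\mathfrak g^\sigma$, with Weyl group $W^\sigma$.

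For a real root $\beta$, the number $\langle\lambda+\rho,\beta^\vee\rangle$ is an affine function of $x$, which we also call a coroot. By [K, Ch. 8], these functions are as follows, with $n\in\mathbb Z$.

* **Case I** (all types except $A_{2\ell}$). Here $X$ is the weight lattice of $\Phi$. The coroots are $\langle x,\alpha^\vee\rangle+n\kappa$ for $\alpha\in\Phi$.
* **Case II** (type $A_{2\ell}$). Here $\Phi=B_\ell$, $X=\mathbb Z^\ell$ and $\mathcal X=(\frac p2+\frac1q\mathbb Z)^\ell$. The coroots are
$$\pm x_i\pm x_j+n\kappa,\qquad \pm2x_i+2n\kappa,\qquad \pm x_i+(n+\tfrac12)\kappa.$$

A coroot is positive if its constant term is positive, or if it is a positive coroot of $\Phi$.

In the next two lemmas we also allow $\mathfrak g=\mathfrak{sl}_2^{\oplus r}$, $r\ge1$, with $\sigma$ permuting the factors cyclically. Then $\hat{\mathfrak g}_\sigma\cong\widehat{\mathfrak{sl}}_2$, $h^\vee=2$, and Case I applies.

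### From twisted to untwisted modules

Let $E$ be a simple finite-dimensional $\mathfrak g$-module, on which loops act by $at^n\mapsto a$. Let $\mathbb V(E)$ be the untwisted module of level $k$ induced from $E$, and let $L_k(E)$ be its simple quotient. The following is a conformal block argument in the spirit of [FS].

**Lemma 7.** *Let $M$ be a twisted $V^k$-module. If the space of coinvariants $(M\otimes E)_{\mathfrak L_-}$ is nonzero, then $\operatorname{Ann}M$ kills $L_k(E)$.*

*Proof.* Let $\mathfrak a$ be the Lie algebra spanned by the elements $a\,t^n(t-1)^j$ with $a\in\mathfrak g_n$, $j\in\mathbb Z_{\le0}$ and $n+j<0$. It acts on $M\otimes\mathbb V(E)$ by expansion at $t=0$ and at $t=1$. The central terms cancel by the residue theorem.

Elements of $\mathfrak a$ have arbitrary polar parts at $1$, and those regular at $1$ form $\mathfrak L_-$. So $M\otimes\mathbb V(E)$ is induced from the $\mathfrak L_-$-module $M\otimes E$. It therefore has a nonzero $\mathfrak a$-invariant functional $\varphi$. For $b\in V^k$ define
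$$F_0(b)(m\otimes e)=\varphi\big(Y(b,z)m\otimes e\big),\qquad F_1(b)(m\otimes e)=\varphi\big(m\otimes Y(b,z-1)e\big).$$
We claim that these two series are the expansions at $z=0$ and $z=1$ of one element of $R=\mathbb C[z^{\pm1/r},(z-1)^{-1}]$.

This is clear for $b=\mathbf 1$. Take $A=a\,t^n(t-z)^j$ with $a\in\mathfrak g_n$, $-1<n\le0$ and $j<0$. Its expansions at $t=0$ and $t=1$ have coefficients in $R$. They define operators $A_0$ on $M$ and $A_1$ on $\mathbb V(E)$. For $i=0,1$ we have
$$\sum_{l\ge0}\binom nl z^{n-l}F_i(a_{(j+l)}b)=-F_i(b)\circ(A_0+A_1).\tag{4}$$
Indeed, the Borcherds identity on the module placed at $i$ writes the left side as $-F_i(b)\circ A_i$ plus one further term. In that term $A$ is expanded in nonnegative powers of $z-i$ and acts after the field of $b$. The coefficients of this expansion lie in $\mathfrak a$. Invariance of $\varphi$ therefore turns the term into $-F_i(b)\circ A_{1-i}$.

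The term $l=0$ in (4) has the invertible coefficient $z^n$. So the claim follows by induction on conformal weight.

If $b\in\operatorname{Ann}M$, then $F_0(b)=0$, and hence $F_1(b)=0$. Thus $\operatorname{Ann}M\cdot\mathbb V(E)$ is a proper submodule of $\mathbb V(E)$. ∎

### Rank one

**Lemma 8.** *Let $\mathfrak g$ be $\mathfrak{sl}_2^{\oplus r}$, or $\mathfrak{sl}_3$ with $\sigma\ne1$. If $L[x]$ is a twisted $L_k$-module, then $x$ is regular dominant and $x\in\mathcal X$.*

*Proof.* Identify $X$ with $\mathbb Z$. The positive root of $\Phi$ is $c=2$ in the first case and $c=1$ in the second. Let $J$ be the maximal submodule of $M[x]$, and let $Z$ be the set of $x'$ such that $L[x']$ is a composition factor of $J$.

*Step 1: $Z$ has points close to $x$.* Let $E$ be the $(p-h^\vee+1)$-st symmetric power of the defining representation of one simple factor. The highest weight of $L_k(E)$ is singular, so $L_k(E)$ is not an $L_k$-module [A2]. The set $\Sigma$ of $\mathfrak t$-weights of $E$ is an arithmetic progression with difference $c$. It has $p$ terms in the first case and $2p-3$ in the second.

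The coinvariants $(M[x]\otimes E)_{\hat{\mathfrak n}_-}$ have weights $x-\bar\rho+\Sigma$. The weights of $J/\hat{\mathfrak n}_-J$ are weights of singular vectors in the contragredient of $J$, so they lie in $Z-\bar\rho$. Hence the weights of $(J\otimes E)_{\hat{\mathfrak n}_-}$ lie in $Z-\bar\rho+\Sigma$.

By Lemma 7, $(L[x]\otimes E)_{\hat{\mathfrak n}_-}=0$. Therefore $x+\Sigma\subset Z+\Sigma$. Equivalently, every translate of $-\Sigma$ that contains $x$ meets $Z$. In particular $Z\neq\emptyset$, so $x$ is real by linkage, and
$$\text{every open interval of length at least }2cp\text{ that contains }x\text{ meets }Z.\tag{5}$$

*Step 2: the walls.* Call the zero of a coroot a *wall* if that coroot is integral at $x$. Walls exist, since $Z\ne\emptyset$. We claim that they form an arithmetic progression whose difference $D$ is $cp/2$ if $x\in\mathcal X$, and $cp$ otherwise.

In Case I the walls are $\kappa\mathbb Z\cap(x+\mathbb Z)$. So $x\in\frac1q\mathbb Z$ and $D=p$. In Case II the walls are
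$$\big(\kappa\mathbb Z\cap(x+\tfrac12\mathbb Z)\big)\ \cup\ \big(\kappa(\tfrac12+\mathbb Z)\cap(x+\mathbb Z)\big).$$
This set is stable under adding $p$, and its differences lie in $\frac p2\mathbb Z$. For odd $q$, we have $D=p/2$ exactly when the second set is nonempty. For even $q$, this happens exactly when the first set is nonempty. In both cases the condition says $x\in\frac p2+\frac1q\mathbb Z$.

*Step 3: conclusion.* By linkage, $Z$ lies in the orbit of $x$ under the reflections in the walls, and $x\notin Z$. If $x$ were a wall, then $(x-2D,x+2D)$ would miss $Z$, contradicting (5).

Number the chambers $C_i$, $i\in\mathbb Z$, consecutively, with $C_0$ dominant. Say $x\in C_j$. Each step in the linkage principle increases the absolute value of the index. So $Z$ misses the open interval between the orbit points in $C_{-|j|-1}$ and $C_{|j|+1}$. This interval has length $(2|j|+2)D$. Now (5) forces $j=0$ and $D=cp/2$. ∎

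### Reduction to rank one

We adapt the method of [A2]. Let $L[x]$ be a twisted $L_k$-module, and let $\alpha\in\Phi_+$. Let $\mathfrak l$ be the centralizer in $\mathfrak g$ of $\ker\alpha\subset\mathfrak t$, and put $\mathfrak s=[\mathfrak l,\mathfrak l]$.

Conjugating $\alpha$ to a simple root by $W^\sigma$ shows two things. First, $\mathfrak l$ is the Levi factor of a $\sigma$-stable parabolic subalgebra $\mathfrak l\oplus\mathfrak m$. Second, $(\mathfrak s,\sigma)$ is one of the pairs in Lemma 8, with $\mathfrak s=\mathfrak{sl}_3$ exactly for the short roots in Case II.

Let $F$ be the charged fermion vertex superalgebra on $\mathfrak m\oplus\mathfrak m^*$. Let $Q\in L_k\otimes F$ be the BRST element for the semi-infinite cohomology of $\mathfrak m[t^{\pm1}]$. It is $\sigma$-invariant and satisfies $Q_{(0)}Q=0$. The diagonal currents give a homomorphism
$$V^{k'}(\mathfrak s)\to\ker Q_{(0)},\qquad k'+h^\vee_{\mathfrak s}=\kappa.$$
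We use Arakawa's theorem [A1, §7]: *for admissible $k$, the induced homomorphism to $Q_{(0)}$-cohomology factors through $L_{k'}(\mathfrak s)$.*

The modes of the $\sigma$-twisted fermions have roots of $\hat{\mathfrak g}_\sigma$ as their weights. Let $F_\sigma$ be the twisted Fock module generated by a vector $\omega$ that is killed by all modes whose weight is a positive root. On $L[x]\otimes F_\sigma$, the zero mode of $Q$ has square zero, and
$$Y(Q_{(0)}b,z)=[Q_{(0)},Y(b,z)].$$
So the cohomology of $L[x]\otimes F_\sigma$ is a twisted $L_{k'}(\mathfrak s)$-module.

The differential preserves the grading by affine weights. The highest weight space is spanned by $v\otimes\omega$, where $v$ is the highest vector of $L[x]$. Hence $v\otimes\omega$ defines a nonzero class, and this class is a highest weight vector for $\hat{\mathfrak s}_\sigma$.

The lowest energy space of $F_\sigma$ is a finite-dimensional $\mathfrak s^\sigma$-module. It is the exterior algebra on zero modes of weights $-\gamma$, for $\gamma\in\Phi_+\setminus\{\alpha\}$, applied to $\omega$. Since $\alpha^\vee$ has trace zero on this space, its eigenvalue on $\omega$ is
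$$\tfrac12\sum_{\gamma\in\Phi_+\setminus\{\alpha\}}\langle\gamma,\alpha^\vee\rangle=\langle\bar\rho,\alpha^\vee\rangle-1.$$
So the shifted highest weight of our class is the restriction of $x$ to $\mathbb C\alpha^\vee$.

The positive coroots of $\hat{\mathfrak s}_\sigma$ are exactly the positive coroots of $\hat{\mathfrak g}_\sigma$ with gradient proportional to $\alpha^\vee$. Applying Lemma 8 for every $\alpha$ shows that $x$ is regular dominant. It also gives $\langle x,\alpha^\vee\rangle\in\frac1q\mathbb Z$ for all $\alpha$ in Case I, and $x_i\in\frac p2+\frac1q\mathbb Z$ for all $i$ in Case II. Thus $x\in\mathcal X$.

## 5. Theorem A: existence and counting

### A first module

Assume for now that we are in Case I, or in Case II with $p$ odd. By [KW], $N_k$ is generated by a space $E$ of singular vectors, which is a simple $\mathfrak g$-module of highest weight $m\theta$, where $m=p-h^\vee+1$.

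The highest weights of the simple $\mathfrak g$-modules that have a nonzero $\mathfrak g^\sigma$-invariant functional form a monoid. Its generators are listed in [Kr, Tabelle 1]. In Bourbaki's numbering they are:

| $(\mathfrak g,\mathfrak g^\sigma)$ | generators | $\theta$ |
|---|---|---|
| $(A_{2\ell-1},C_\ell)$ | $\omega_2,\omega_4,\dots,\omega_{2\ell-2}$ | $\omega_1+\omega_{2\ell-1}$ |
| $(D_{\ell+1},B_\ell)$, $\ell\ge3$ | $\omega_1$ | $\omega_2$ |
| $(E_6,F_4)$ | $\omega_1,\omega_6$ | $\omega_2$ |
| $(D_4,G_2)$ | $\omega_1,\omega_3,\omega_4$ | $\omega_2$ |
| $(A_{2\ell},B_\ell)$ | $2\omega_1,\dots,2\omega_{2\ell}$ | $\omega_1+\omega_{2\ell}$ |

In no row does $m\theta$ lie in the monoid. In the last row this is because $m=p-2\ell$ is odd. The top space of $L[\bar\rho]$ is the trivial module, so Lemma 6 gives $E\subset\operatorname{Ann}L[\bar\rho]$. Thus $L[\bar\rho]$ is a twisted $L_k$-module.

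### All modules

Call a coset of $X$ in $\mathcal X$ *good* if it contains some $x$ for which $L[x]$ is a twisted $L_k$-module. Such an $x$ is regular dominant by §4.

Every regular dominant point of a good coset gives an $L_k$-module. Indeed, two weights $\lambda,\lambda'$ in one coset differ by an integral weight of level zero. So $\lambda+\Lambda=\lambda'+\Lambda'$ for some dominant integral $\Lambda,\Lambda'$, and we apply Proposition 3 twice.

The group $\widetilde W=W^\sigma\ltimes\kappa X$ permutes the real coroots. It acts transitively on $\mathcal X/X$, because $\kappa X+X=\frac1qX$. It is generated by the simple reflections $s_i$ and the subgroup $\Omega$ that preserves the positive coroots. We show that these generators preserve goodness.

If $\alpha_i$ is integral on a coset, then $s_i$ fixes that coset. Otherwise Corollary 5(1) applies.

For $\Omega$, identify $\mathfrak t^*$ with $\mathfrak t$. An element $y\in X$ differs from a coweight of $\mathfrak g$ by an element of $(1-\sigma)\mathfrak h$. So $\sigma e^{2\pi i\operatorname{ad}y}$ is conjugate to $\sigma$ under $\exp(\operatorname{ad}\mathfrak h)$. Li's $\Delta$-operator for $y$, followed by this conjugation, therefore takes $\sigma$-twisted $L_k$-modules to $\sigma$-twisted $L_k$-modules. This operation is pullback along an automorphism of $\hat{\mathfrak g}_\sigma$ that acts on the Cartan subalgebra as the translation by $y$.

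Elements of $W^\sigma$ lift to inner automorphisms of $\mathfrak g$ that commute with $\sigma$. So each $g\in\Omega$ is induced by an automorphism that preserves both $\hat{\mathfrak n}_+$ and the class of twisted $L_k$-modules. It takes $L[x]$ to $L[gx]$.

The coset of $\bar\rho$ is good, so all cosets are good.

It remains to treat Case II with $p$ even, so that $q$ is odd. Let $\Lambda$ be the dominant integral weight of level one, for which $\bar\Lambda=(\frac12,\dots,\frac12)$. If $x\in\mathcal X$ is regular dominant, then $x+\bar\Lambda$ is regular dominant at level $k+1$ and lies in $(\frac{p+q}2+\frac1q\mathbb Z)^\ell$. The numerator $p+q$ of $\kappa+1$ is odd. The case already proved and Proposition 3 now show that $L[x]$ is an $L_k$-module. This proves Theorem A(1).

### Counting

There are $q^\ell$ cosets. The regular dominant points in a coset correspond to the regular orbits of its integral Weyl group. By transitivity of $\widetilde W$, their number is the same in every coset. We count them in $p\bar\rho+X$.

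In Case I they correspond to the solutions of $\sum a_in_i\le p-h^\vee$ in nonnegative integers, where the $a_i$ are the coefficients of the highest coroot of $\Phi$. Up to order, these coefficients are $(1,2,\dots,2)$, $(2,2,3,4)$ or $(2,3)$. They are also the sums of the coefficients of $\theta$ over the $\sigma$-orbits of nodes. So the number of solutions is $n_\sigma$.

In Case II the conditions are $\frac p2>x_1>\dots>x_\ell>0$ with $x_i\in\frac p2+\mathbb Z$. There are $\binom{\lfloor(p-1)/2\rfloor}{\ell}=n_\sigma$ solutions. This proves Theorem A(2).

*Remark.* In Case II with $q$ even, two cosets consist of $\mathfrak g^\sigma$-integral weights. In all other cases only one does. So there are $2n_\sigma$ or $n_\sigma$ simple ordinary twisted modules, respectively. For $\kappa=(2\ell+1)/2$ we recover Kanade's $2^\ell$ modules, two of them ordinary.

## 6. Theorem A: complete reducibility

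By [DLM], $A_\sigma(L_k)=U(\mathfrak g^\sigma)/I$ for some ideal $I$, and every module over this algebra is the top space of a twisted $L_k$-module that it generates.

**Proof of A(3).** Let $M$ be as in the statement, and put $M^+=M^{\hat{\mathfrak n}_+}$. The Harish-Chandra projection of the zero weight part of $I$ is an ideal of $S(\mathfrak t)$ that kills $M^+$. Its zeros are the finitely many $\bar\lambda$ from A(1). So $\mathfrak t$ acts locally finitely on $M^+$.

*Step 1: each $\mathfrak t$-eigenvector in $M^+$ generates a simple module.* By A(1), all composition factors of the highest weight module it generates have regular dominant highest weight. A linkage class contains at most one such weight.

*Step 2: $\mathfrak t$ acts semisimply on $M^+$.* We follow an argument of Gorelik and Kac [GK]. If the claim fails, then $M^+$ contains a $\mathfrak t$-module $\mathbb C[\epsilon]/(\epsilon^2)$ on which $\mathfrak t$ acts by $\bar\lambda+\epsilon\nu$, with $\nu\neq0$. By Step 1, the module $Y$ that it generates is an extension of $L(\lambda)$ by itself.

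Let $M^j$ be the Jantzen filtration of $M(\lambda)$ along the curve $\lambda+\epsilon\nu+\epsilon^2\rho$. The image of the Shapovalov map modulo $\epsilon^2$ has character $2\operatorname{ch}L(\lambda)+\operatorname{ch}(M^1/M^2)$. This image is a quotient of $Y$, so $M^1=M^2$. The determinant formula of [KK] gives
$$\sum_{j\ge1}\operatorname{ch}M^j=\sum_{\gamma\in\Delta(\lambda),\ \gamma>0}o_\gamma\operatorname{ch}M(s_\gamma\cdot\lambda),$$
where $o_\gamma=1$ if $(\nu|\gamma)\ne0$, and $o_\gamma=2$ otherwise.

Let $\beta$ be a simple root of $\Delta(\lambda)$. The multiplicity of $L(s_\beta\cdot\lambda)$ is $o_\beta$ on the right and at least $2$ on the left. So $(\nu|\beta)=0$. Since $x\in\mathcal X$, the restrictions of the integral roots span $\mathfrak t^*$. Hence $\nu=0$, a contradiction.

*Step 3: every extension $0\to L(\mu)\to Y\to L(\lambda)\to0$ of twisted $L_k$-modules splits.* Grade $Y$ by the generalized eigenspaces of $\mathfrak t$ and the Sugawara operator $L_0$. If $\mu\not>\lambda$, the generalized $\lambda$-weight space lies in $Y^+$, and Steps 1 and 2 split the sequence. If $\mu>\lambda$, the contragredient of $Y$ has a highest weight vector of weight $\mu$. By linkage, the submodule it generates does not contain $L(\lambda)$, so the sequence splits again.

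*Step 4: conclusion.* The submodule $M_0$ generated by $M^+$ is semisimple. Suppose $M_0\ne M$, and choose $v\notin M_0$ whose image in $M/M_0$ is a highest weight vector. This condition involves only finitely many vectors of $M_0$. So $v$ is already a highest weight vector modulo some submodule $M_1\subset M_0$ of finite length. By Step 1, $M_1+U(\hat{\mathfrak g}_\sigma)v$ has finite length. By Step 3 it is semisimple, and so it lies in $M_0$. This is a contradiction. ∎

**Proof of A(4).** Compare [AvE] for the untwisted case. Put $U=U(\mathfrak g^\sigma)$ and $A=U/I$. The weights $\bar\lambda$ from A(1) are regular dominant for $\mathfrak g^\sigma$, so the annihilators of the top spaces are maximal ideals. Let $J_0$ be their intersection.

By Duflo's theorem these are all the primitive ideals containing $I$, so $J_0/I$ is nilpotent. Thus $A=\prod_\chi A_\chi$, where $\chi$ runs over the central characters of the $\bar\lambda$, and $(\ker\chi)^n$ kills $A_\chi$ for some $n$.

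Fix $\chi$ and a corresponding $\bar\lambda$. Let $\widetilde M$ be induced from the module $S(\mathfrak t)/\mathfrak m_{\bar\lambda}^n$ of the Borel subalgebra, where $\mathfrak m_{\bar\lambda}$ is the maximal ideal of $\bar\lambda$. Since $\bar\lambda$ is regular dominant, the functor $-\otimes_U\widetilde M$ is exact and faithful on Harish-Chandra bimodules killed on the right by $(\ker\chi)^n$ [So].

By A(3), $J_0$ kills every $A$-module on which $\mathfrak n_+^\sigma$ acts locally nilpotently. In particular it kills $A_\chi\otimes_U\widetilde M$. So the injective map $J_0A_\chi\otimes_U\widetilde M\to A_\chi\otimes_U\widetilde M$ is zero. Hence $J_0A_\chi=0$ for every $\chi$, and $I=J_0$. The Chinese remainder theorem finishes the proof. ∎

## 7. Proof of Theorem B

Now $\sigma=1$, and $\kappa$ is any positive rational number. The group $\mathsf W$ is the same at all levels $k+n$, $n\in\mathbb Z_{\ge0}$. Its simple reflections are those of the finite Weyl group $W$ together with one more. The extra reflection has coroot $qK-\vartheta^\vee$, where $\vartheta$ is the highest root or the highest short root.

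### Cells and characters

Let $C_z=\sum_yP_{y,z}(1)\,y\in\mathbb Z[\mathsf W]$ be the Kazhdan–Lusztig basis, and define functionals $D_w$ by $D_w(C_z)=\delta_{w,z}$. The preorder $w\le_Lz$ is generated by the condition that $D_w(hC_z)\ne0$ for some $h\in\mathbb Z[\mathsf W]$. The preorder $\le_R$ is defined using $C_zh$, and $\le_{LR}$ is generated by both. By positivity, these are the usual cell preorders. We need three facts.

* **(C1)** If $w\le_Rz$, every left descent of $z$ is a left descent of $w$. Also, $w$ is longest in $w\mathsf W_\xi$ if and only if $w\le_Lw_\xi$.
* **(C2)** If $w\le_Lz$ and $w\sim_{LR}z$, then $w\sim_Lz$ [Lu].
* **(C3)** Every left cell contains an element with no left descent in $W$.

For (C3), the elements with no left descent in $W$ form a right cell inside each two-sided cell [LX]. A left cell and a right cell in the same two-sided cell always meet [Lu, §3].

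For $M\in\mathcal O_\xi$, define a functional on $\mathbb Z[\mathsf W]$ by $\phi_M(y)=c_M(y\cdot\xi)$. The Kashiwara–Tanisaki character formula [KT] says that, for $w$ longest in its coset,
$$\phi_{L(w\cdot\xi)}(y)=\sum_{u\in\mathsf W_\xi}D_w(yu).\tag{6}$$
If $z$ is longest in its coset, then $C_zu=C_z$ for $u\in\mathsf W_\xi$. Therefore
$$[M:L(z\cdot\xi)]=\phi_M(C_z)/|\mathsf W_\xi|.\tag{7}$$

**Lemma 9.** *If $w\le_Lz\le_Lw_\xi$, then $\operatorname{Ann}L(w\cdot\xi)\subset\operatorname{Ann}L(z\cdot\xi)$.*

*Proof.* We may assume that $w\ne z$ and $D_w(sC_z)\ne0$ for a simple reflection $s$ of $\mathsf W$. By (6) and (7), $L(z\cdot\xi)$ has multiplicity $D_w(sC_z)$ in the character of $L(w\cdot\xi)$ reflected by $s$. Now apply Corollary 5(2). ∎

By Lemma 9 and (C3), we can replace any $\lambda\in P_k$ by a weight whose finite part is dominant integral, without changing $\operatorname{Ann}L(\lambda)$ or the left cell of $w(\lambda)$.

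### Wall-crossing

Fix a large integer $n$. Put $k'=k+n$ and $\xi'=k'\Lambda_0$, which is regular dominant. Write $L'(w)=L(w\cdot\xi')$.

For each simple reflection $s$ of $\mathsf W$, choose a dominant $\xi_s\in P_{k+n_s}$ with stabilizer $\{1,s\}$ and $0\le n_s<n$. This is possible for large $n$, because the coefficients of $\vartheta^\vee$ are coprime. The weight $\xi'-\xi_s$ is integral of positive level, so it is Weyl conjugate to a dominant integral weight $\Lambda_s$. Let $T_s:\mathcal O_{\xi_s}\to\mathcal O_{\xi'}$ be the corresponding functor from §2.

We use Fiebig's theorem [F]: *$T_s$ has an exact two-sided adjoint $T_s^*$, and $T_s^*M(y\cdot\xi')=M(y\cdot\xi_s)$.* It is stated there for modules with finite Verma flags. Above the critical level these include the projective covers of all simple modules, so the adjoint pair extends to the whole blocks.

The functor $\theta_s=T_sT_s^*$ is exact and self-adjoint. Applying it to projective covers and using BGG reciprocity gives
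$$\phi_{\theta_sM}(h)=\phi_M(hC_s),\qquad C_s=1+s.\tag{8}$$

**Lemma 10.** *For $M\in\mathcal O_{\xi'}$ we have $\operatorname{Ann}M\subset\operatorname{Ann}\theta_sM$.*

*Proof.* Consider the adjunction map
$$M\to\theta_sM\subset T_s^*M\otimes L(\Lambda_s).$$
Under the separate actions on the two factors, its image generates a submodule $M'\otimes L(\Lambda_s)$. The quotient map $T_s^*M\to T_s^*M/M'$ is adjoint to zero, so $M'=T_s^*M$.

An element of $\operatorname{Ann}M$, acting diagonally, kills the image of $M$. By Lemma 1 it kills all of $T_s^*M\otimes L(\Lambda_s)$. ∎

### The annihilator determines the cell

**Proposition 11.** *Let $\lambda,\mu\in P_k$. If $\operatorname{Ann}L(\lambda)\subset\operatorname{Ann}L(\mu)$, then $w(\lambda)\le_{LR}w(\mu)$.*

*Proof.* We may assume that $\bar\lambda$ and $\bar\mu$ are dominant integral. Put $I=\operatorname{Ann}L(\lambda)$, $w=w(\lambda)$ and $z=w(\mu)$. Then $z$ has no left descent in $W$. Take $n$ large, and set $B=V^{k'}/I^{[n]}$. We prove two claims, which together give $w\le_Rz$.

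*Claim 1: every composition factor $L'(y)$ of $B$ satisfies $w\le_Ry$.*

Let $L(\Lambda)$ be the integrable module of level $n$ whose top space is dual to that of $L(\lambda)$. The top space of $L(\lambda)\otimes L(\Lambda)$ contains a nonzero $\mathfrak g$-invariant vector. This vector generates a quotient of $V^{k'}$. By Lemma 2 that quotient has annihilator $I^{[n]}$, so it is $B$.

By (1), (6) and (7), the multiplicity of $L'(y)$ in $L(\lambda)\otimes L(\Lambda)$ equals $D_w(C_yh)$ for some $h\in\mathbb Z[\mathsf W]$. This proves Claim 1.

*Claim 2: some composition factor $L'(y)$ of $B$ satisfies $y\le_Rz$.*

Write $\mu=z\cdot\xi$, and now let $\Lambda$ be the dominant integral conjugate of $\xi'-\xi$. By (2), (6) and (7), $L'(z)$ occurs in $L(\mu)\otimes L(\Lambda)$. Since $I$ kills $L(\mu)$, the ideal $I^{[n]}$ kills $L'(z)$.

Take a reduced expression $z=t_1\cdots t_m$ and put $\Theta=\theta_{t_1}\cdots\theta_{t_m}$. By (8),
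$$[\Theta L'(z):L'(1)]=D_z(C_{t_1}\cdots C_{t_m})=1.$$
So $\Theta L'(z)$ contains a highest weight vector $v$ of weight $k'\Lambda_0$. Let $Y$ be the submodule generated by $v$.

By (8), every composition factor $L'(y)$ of $Y$ satisfies $z\le_Ry$. By (C1), no such $y$ is a simple reflection of $W$. Hence $f_iv=0$ for the finite simple roots, and $Y$ is a quotient of $V^{k'}$. By Lemma 10, $I^{[n]}$ kills $Y$. So $Y$ is a quotient of $B$.

Finally, the inclusion $Y\subset\Theta L'(z)$ is adjoint to a nonzero map
$$\theta_{t_m}\cdots\theta_{t_1}Y\to L'(z).$$
By (8), $\phi_Y(C_zh)\ne0$ for some $h$. So $Y$ has a composition factor $L'(y)$ with $y\le_Rz$. This proves Claim 2. ∎

**Lemma 12.** *For every $\lambda\in P_k$, some simple module in the vacuum block has the same annihilator as $L(\lambda)$.*

*Proof.* We may assume that $L=L(\lambda)$ has a finite-dimensional top space. Put $I=\operatorname{Ann}L$ and $B=V^k/I$. Let $B^+$ be the space of vectors in $B$ killed by $t\mathfrak g[t]$.

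By Lemma 6, each simple homogeneous $\mathfrak g$-submodule of $B^+$ embeds in $\operatorname{End}L_{\rm top}$. Its conformal weight is its Casimir eigenvalue divided by $2\kappa$. So only finitely many conformal weights occur, and $B^+$ is finite-dimensional.

Every nonzero ideal of $B$ meets $B^+$. Choose one whose intersection with $B^+$ has minimal dimension, and let $S$ be the ideal generated by that intersection. Then $S$ is a simple module in the vacuum block, and $I\subset\operatorname{Ann}S$.

Conversely, let $a\in\operatorname{Ann}S$ and $0\ne b\in S$. Then $a_{(j)}b=0$ for all $j$, so weak associativity gives $Y(a,z_1)Y(b,z_2)=0$ on $L$. Since $Y(b,z_2)\ne0$ on $L$, the field $Y(a,z_1)$ kills a nonzero vector. By Lemma 1, $a\in I$. ∎

### End of the proof

Let $\mathbf c$ be the two-sided cell of $w(k\Lambda_0)$. If $L(\lambda)$ is an $L_k$-module, its annihilator is $N_k=\operatorname{Ann}L(k\Lambda_0)$. Proposition 11, applied in both directions, gives $w(\lambda)\in\mathbf c$. This is one half of B(1).

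Next, suppose $L(w\cdot\xi)$ is an $L_k$-module, with $w\le_Lw_\xi$. By Lemma 9, $L(\xi)=L(w_\xi\cdot\xi)$ is also an $L_k$-module. So $w$ and $w_\xi$ both lie in $\mathbf c$, and (C2) gives $w\sim_Lw_\xi$. Conversely, Lemma 9 shows that all $L(z\cdot\xi)$ with $z\sim_Lw_\xi$ have the same annihilator. This proves B(2).

Finally, suppose $w(\lambda)\in\mathbf c$. Let $\xi$ be the dominant weight of the vacuum block. By Lemma 12, $\operatorname{Ann}L(\lambda)=\operatorname{Ann}L(z\cdot\xi)$ for some $z\le_Lw_\xi$. Proposition 11 gives $z\in\mathbf c$. Since $w_\xi\in\mathbf c$, (C2) gives $z\sim_Lw_\xi$. By B(2) the common annihilator is $N_k$. This proves B(1). ∎

## References

* [ADS] D. Adamović, X. Dai, K. Sun, *Classification of quasi-lisse simple affine vertex algebras*, arXiv:2611.12723.
* [AM] D. Adamović, A. Milas, *Vertex operator algebras associated to modular invariant representations for $A_1^{(1)}$*, Math. Res. Lett. 2 (1995).
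* [A1] T. Arakawa, *Two-sided BGG resolutions of admissible representations*, Represent. Theory 18 (2014).
* [A2] T. Arakawa, *Rationality of admissible affine vertex algebras in the category $\mathcal O$*, Duke Math. J. 165 (2016).
* [AvE] T. Arakawa, J. van Ekeren, *Rationality and fusion rules of exceptional W-algebras*, arXiv:1905.11473.
* [DGK] V. Deodhar, O. Gabber, V. Kac, *Structure of some categories of representations of infinite-dimensional Lie algebras*, Adv. Math. 45 (1982).
* [DLM] C. Dong, H. Li, G. Mason, *Twisted representations of vertex operator algebras*, Math. Ann. 310 (1998).
* [F] P. Fiebig, *Centers and translation functors for the category $\mathcal O$ over Kac–Moody algebras*, Math. Z. 243 (2003).
* [FM] I. Frenkel, F. Malikov, *Annihilating ideals and tilting functors*, Funct. Anal. Appl. 33 (1999).
* [FS] E. Frenkel, M. Szczesny, *Twisted modules over vertex algebras on algebraic curves*, Adv. Math. 187 (2004).
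* [FZ] I. Frenkel, Y. Zhu, *Vertex operator algebras associated to representations of affine and Virasoro algebras*, Duke Math. J. 66 (1992).
* [GK] M. Gorelik, V. Kac, *On complete reducibility for infinite-dimensional Lie algebras*, Adv. Math. 226 (2011).
* [GS] M. Gorelik, V. Serganova, *Snowflake modules and Enright functor for Kac–Moody superalgebras*, arXiv:1906.07074.
* [JSW] C. Jiang, J. Song, T. Wu, *Maximal ideals of universal affine vertex algebras*, arXiv:2612.10317.
* [Jin] S. Jin, *Subregular affine cells and the level $-1$ vertex algebra of type $D$*, arXiv:2608.11997.
* [K] V. Kac, *Infinite-dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.
* [KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).
* [KW] V. Kac, M. Wakimoto, *Modular invariant representations of infinite-dimensional Lie algebras and superalgebras*, Proc. Natl. Acad. Sci. USA 85 (1988).
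* [Kan] S. Kanade, *$A_{2l}^{(2)}$ at level $-l-\frac12$*, arXiv:2008.00108.
* [KT] M. Kashiwara, T. Tanisaki, *Characters of irreducible modules with non-critical highest weights over affine Lie algebras*, in Representations and Quantizations (Shanghai, 1998), 2000.
* [Kr] M. Krämer, *Sphärische Untergruppen in kompakten zusammenhängenden Liegruppen*, Compositio Math. 38 (1979).
* [Li] H. Li, *Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules*, Contemp. Math. 193 (1996).
* [Lu] G. Lusztig, *Cells in affine Weyl groups II*, J. Algebra 109 (1987).
* [LX] G. Lusztig, N. Xi, *Canonical left cells in affine Weyl groups*, Adv. Math. 72 (1988).
* [SYZ] P. Shan, W. Yan, Q. Zhao, *Affine vertex algebras and an affine analog of Barbasch–Vogan's construction*, arXiv:2608.00428.
* [So] W. Soergel, *Équivalences de certaines catégories de $\mathfrak g$-modules*, C. R. Acad. Sci. Paris Sér. I 303 (1986).
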